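\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{examples}[theorem]{Examples}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\bt}{{\bm{t}}}
\newcommand{\tot}[1]{\lVert #1 \rVert}
\newcommand{\fl}[1]{\lfloor #1 \rfloor}
\newcommand{\demph}{\textbf}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\SL}{SL}
\renewcommand{\theenumi}{\roman{enumi}}

\title[The best constant in Brunn--Minkowski stability]
{The best constant in Brunn--Minkowski stability for a single set}
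\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A compact subset of $\R^n$ that has almost the same volume as its set of
midpoints has almost the same volume as its convex hull. We find the best
constant in this statement: the volume added by taking the convex hull is at
most $2^n/n + o(1)$ times the volume added by taking midpoints. We also prove,
in every dimension, the sharp inequalities for sup-convolution conjectured by
van Hintum, Spink and Tiba. Both results are localised to simplices with
vertices in the given set. There they follow from a splitting theorem for
slices of a cube, proved by invariant theory in characteristic~$p$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Averaging a set with itself moves it towards its convex hull. For a compact
set $A \sub \R^n$ and $0 < t \leq 1/2$, we have
\[
A \sub tA + (1 - t)A \sub \conv(A).
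\]
The first inclusion is the case of two equal sets in the Brunn--Minkowski
inequality. When $A$ has positive volume, that inclusion preserves volume only
if $A$ is convex. So the volume added by averaging and the volume added by
taking the convex hull are both measures of nonconvexity. Many such measures
are surveyed by Fradelizi, Madiman, Marsiglietti and Zvavitch~\cite{FMMZ}, and
their behaviour under averaging is still being worked out (see, for instance,
van Hintum~\cite{vH}).

The stability problem is to bound the second of these two volumes in terms of
the first. Christ~\cite{Christ} proved that if the first is small relative to
$A$ then so is the second, and Figalli and Jerison~\cite{FJ1} gave an explicit
rate. They later obtained a linear bound in dimensions up to three, and
conjectured one in general~\cite{FJ2}. Van Hintum, Spink and Tiba~\cite{HST1}
proved the conjecture: writing $|\cdot|$ for volume,
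\begin{equation}
\label{eq:linear}
|\conv(A) \setminus A|
\leq
\frac{C_n}{t} \, \bigl| (tA + (1 - t)A) \setminus A \bigr|
\end{equation}
whenever the right-hand side is small enough relative to $|A|$. The theory has
since been extended to two different sets by Figalli, van Hintum and
Tiba~\cite{FHT}.

Our question is this: how large must $C_n$ be?

The proof in~\cite{HST1} gives a constant of size $e^{O(n \log n)}$, and an
example of the same authors shows that $C_n$ cannot be less than $2^{n-1}/n$.
Our main theorem (Theorem~\ref{thm:main}) is that \eqref{eq:linear} holds for
every constant $C_n > 2^{n-1}/n$, in every dimension $n \geq 2$ and for every
$t$. It also gives the best constant when $tA + (1 - t)A$ is replaced by the
average $(A + \cdots + A)/m$ of $m$ copies of $A$.

In pursuit of these constants, van Hintum, Spink and Tiba~\cite{HST2} studied
the corresponding problem for functions. Let $f$ be a bounded function on a
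convex body $C \sub \R^k$. Write $\hat{f}$ for its least concave majorant, and
$f^{*m}(z)$ for the supremum of $\frac{1}{m}\sum f(x_j)$ over all
$x_1, \ldots, x_m \in C$ with average $z$. They conjectured that
\begin{equation}
\label{eq:conj}
\int_C (f^{*m} - f) \geq c_{k,m} \int_C (\hat{f} - f),
\qquad \text{where} \quad
c_{k,m} = \frac{k + 1}{m^{k+1}} \sum_{l = 1}^{m - 1} l^k,
\end{equation}
together with a companion inequality for two functions, and they proved both
for $k \leq 3$. As far as we know, those were the only dimensions in which the
conjectures had been settled. We prove them for all $k$
(Theorem~\ref{thm:supconv}).

Our approach is reminiscent of a principle that Do\~na Mateo and
Leinster~\cite{DL} used to classify closed Euclidean sets up to magnitude
homology equivalence: the nonconvexity of a closed set is carried by its
\emph{empty simplices}, those that meet it in their vertices alone.
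We cut the convex hull into simplices, assume
nothing about each one except that its vertices are available, and calculate
how much the vertices contribute to an average. The worst case turns out to be
a set whose hull has a single empty simplex as a facet. Reduction to a simplex
is also the first step in~\cite{HST1} and~\cite{HST2}. What is new here is the
exact calculation on a simplex of any dimension, and a passage from functions
to sets that loses nothing in the constant.

The calculation comes down to a question of probability. Slice the unit cube by
the hyperplanes on which the sum of the coordinates is constant. Can a uniform
random point of the slice at height $a + b$ be written as the sum of uniform
random points of the slices at heights $a$ and $b$? The need for a statement of
this kind, at integer heights, was identified in~\cite{HST2}. We show that the
answer is always yes (Theorem~\ref{thm:split}). The reason is algebraic: the
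lattice points of a slice index a basis of an irreducible representation of the
special linear group in characteristic~$p$.

We begin with empty simplices and the extremal examples
(Section~\ref{sec:empty}), then prove the splitting theorem
(Section~\ref{sec:split}). In Section~\ref{sec:gains}, we use it to express a
random point of a simplex as an average of vertices and uniform points. The
inequalities for functions follow quickly (Section~\ref{sec:supconv}). Sets
take more work, since their missing volume may cluster around faces of any
dimension. This is dealt with in Section~\ref{sec:simplex}, and the main
theorem is assembled in Section~\ref{sec:main}.

\section{Empty simplices}
\label{sec:empty}

\begin{definition}
Let $X \sub \R^k$. A simplex is \demph{$X$-empty} if its intersection with $X$
is its set of vertices.
\end{definition}

When $X$ is closed, every point of $\conv(X)$ lies in an $X$-empty simplex
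(Theorem~3.1 of~\cite{DL}). Since we are going to integrate, we need simplices
that do not overlap. For finite sets, the exchange of vertices used in the
proof of that theorem provides them. A \demph{tiling} of a $k$-dimensional
polytope is an expression of it as a finite union of $k$-dimensional polytopes
with disjoint interiors.

\begin{lemma}
\label{lemma:tiling}
Let $X \sub \R^k$ be finite. Every $k$-dimensional polytope with vertices in
$X$ can be tiled by $X$-empty simplices.
\end{lemma}

\begin{proof}
There is a tiling by simplices with vertices in $X$: by induction, tile the
facets not containing a chosen vertex, and take cones from that vertex. Choose
such a tiling with as many pieces as possible. If a piece
$\conv\{x_0, \ldots, x_k\}$ contained a further point $x$ of $X$, it would be
tiled by the nondegenerate simplices obtained by exchanging one $x_i$ for $x$.
There are at least two of these, contradicting maximality.
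\end{proof}

For a vector $x$ with nonnegative coordinates, write $\tot{x}$ for the sum of
the coordinates and $\fl{x}$ for the vector of their integer parts. The
standard simplex is
\[
\Delta_k = \{ x \in [0, \infty)^{k+1} : \tot{x} = 1 \},
\]
with vertices $e_0, \ldots, e_k$. Let $k \geq 1$ and let $Z$ be a uniform
random point of $\Delta_k$. Each coordinate of $Z$ is at least $x \in [0, 1]$
with probability $(1 - x)^k$. Hence for every integer $m \geq 2$,
\begin{equation}
\label{eq:mean}
\frac{1}{m} \, \E \tot{\fl{mZ}}
=
\frac{k + 1}{m} \sum_{l = 1}^{m - 1} \Bigl( 1 - \frac{l}{m} \Bigr)^k
=
c_{k,m}.
\end{equation}
This explains the constant in~\eqref{eq:conj}: if $z$ is the average of $m$
points of $\Delta_k$, then at most $\tot{\fl{mz}}$ of them are vertices. The
following examples, essentially those of van Hintum, Spink and Tiba, rest on
this observation.

\begin{examples}
\label{egs:sharp}
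\begin{enumerate}
\item
\label{eg:function}
Let $f \colon \Delta_k \to \R$ be the indicator function of the set of
vertices. Then $\hat{f} = 1$ and $f^{*m}(z) \leq \tot{\fl{mz}}/m$.
By~\eqref{eq:mean}, inequality~\eqref{eq:conj} cannot hold with any constant
greater than $c_{k,m}$.

\item
\label{eg:set}
Let $n \geq 2$ and $s > 0$. Place an empty simplex just above a prism:
\[
A = \bigl( \Delta_{n-1} \times [0, 1] \bigr)
\cup \bigl( \{e_0, \ldots, e_{n-1}\} \times \{1 + s\} \bigr).
\]
Then $|\conv(A) \setminus A| = s|A|$. The fibre of $(A + \cdots + A)/m$ over
$z \in \Delta_{n-1}$ is contained in $[0, 1 + s\tot{\fl{mz}}/m]$, so
\[
\Bigl| \frac{A + \cdots + A}{m} \setminus A \Bigr|
\leq
c_{n-1,m} \, |\conv(A) \setminus A|.
\]
Both sides tend to $0$ with $s$. For $m = 2$, the constant is $n/2^n$.
\end{enumerate}
\end{examples}

We will need to compare these constants across dimensions.

\begin{lemma}
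\label{lemma:monotone}
$c_{k+1,m} \leq c_{k,m}$ for all $k \geq 0$ and $m \geq 1$.
\end{lemma}

\begin{proof}
The claim is that
$(k + 2) \sum_{l = 1}^{m-1} l^{k+1} \leq (k + 1) m \sum_{l = 1}^{m-1} l^k$,
which is trivial for $m = 1$. When $m$ is replaced by $m + 1$, the right-hand
side minus the left-hand side increases by
$(k + 1) \sum_{l = 1}^{m} l^k - m^{k+1}$. This is nonnegative, by comparison
with $\int_0^m x^k \, dx$.
\end{proof}

\section{A splitting theorem for slices of the cube}
\label{sec:split}

Fix $k \geq 1$. For $0 < a < k + 1$, the slice
\[
H(a) = \{ x \in [0, 1]^{k+1} : \tot{x} = a \}
\]
is a $k$-dimensional polytope. The slices at integer heights are the
hypersimplices, and $H(1) = \Delta_k$.

\begin{theorem}
\label{thm:split}
Let $a, b > 0$ with $a + b < k + 1$. There exist random vectors $X$ and $Y$,
uniform on $H(a)$ and $H(b)$ respectively, such that $X + Y$ is uniform on
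$H(a + b)$.
\end{theorem}

The vectors $X$ and $Y$ are of course not independent. When $a + b \leq 1$, the
three slices are homothetic and we can take $Y = (b/a)X$. In general, they have
three different shapes.

We prove a discrete version first. Let $p$ be a prime and $K$ an algebraic
closure of the field with $p$ elements. Put
\[
R = K[x_0, \ldots, x_k]/(x_0^p, \ldots, x_k^p).
\]
For $0 \leq d \leq (k + 1)(p - 1)$, the part $R_d$ of degree $d$ has as a basis
the monomials $x^\alpha$ with $\alpha$ in
\[
L_d = \bigl\{ \alpha \in \{0, \ldots, p - 1\}^{k+1} : \tot{\alpha} = d \bigr\}.
\]
The $p$th power of a linear form is a linear combination of
$x_0^p, \ldots, x_k^p$. Hence $\SL_{k+1}(K)$ acts on the graded algebra $R$ by
linear substitutions. The next fact is well known.

\begin{lemma}
\label{lemma:irred}
Each $R_d$ is an irreducible representation of $\SL_{k+1}(K)$.
\end{lemma}

\begin{proof}
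Let $V$ be a nonzero invariant subspace. The diagonal subgroup acts on distinct
monomials of degree $d$ by distinct characters, so $V$ is spanned by monomials.
Suppose that $x^\alpha \in V$, and let $i \neq j$ with $\alpha_i > 0$ and
$\alpha_j < p - 1$. Substituting $x_i + x_j$ for $x_i$ gives an element of $V$
in which $x^{\alpha - e_i + e_j}$ has coefficient $\alpha_i$, and this is
nonzero in $K$. So $x^{\alpha - e_i + e_j} \in V$. Any two elements of $L_d$
are joined by a sequence of such moves, so $V = R_d$.
\end{proof}

We combine this with a theorem of Kempf (Theorem~3.4 and Corollary~3.5
of~\cite{Kempf}), which is valid in every characteristic.

\begin{theorem}[Kempf]
\label{thm:kempf}
Let $G$ be a connected semisimple algebraic group over an algebraically closed
field, and let $v$ be a nonzero vector in a finite-dimensional rational
representation of $G$. If $0$ is in the Zariski closure of the orbit of $v$,
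then the stabiliser of $v$ is contained in a proper parabolic subgroup of $G$.
\end{theorem}

\begin{proposition}
\label{propn:discrete}
Let $d, d' \geq 0$ be integers with $d + d' \leq (k + 1)(p - 1)$. There is a
probability distribution on
\[
\Omega =
\{ (\alpha, \beta) \in L_d \times L_{d'} : \alpha + \beta \in L_{d + d'} \}
\]
under which $\alpha$, $\beta$ and $\alpha + \beta$ are uniform on $L_d$,
$L_{d'}$ and $L_{d + d'}$.
\end{proposition}

\begin{proof}
The multiplication $R_d \otimes R_{d'} \to R_{d + d'}$ corresponds to the
tensor
\[
T = \sum_{(\alpha, \beta) \in \Omega}
(x^\alpha)^* \otimes (x^\beta)^* \otimes x^{\alpha + \beta}
\ \in \ R_d^* \otimes R_{d'}^* \otimes R_{d + d'}.
\]
It is nonzero, since every element of $L_{d + d'}$ is the sum of an element of
$L_d$ and an element of $L_{d'}$. Let
$G = \SL(R_d) \times \SL(R_{d'}) \times \SL(R_{d + d'})$. The group
$\SL_{k+1}(K)$ is perfect, so it acts on each of the three spaces with
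determinant $1$. Its image in $G$ fixes $T$. Every proper parabolic subgroup of
$G$ preserves a proper nonzero subspace of one of the three spaces, and so
cannot contain this image, by Lemma~\ref{lemma:irred}. It follows from
Theorem~\ref{thm:kempf} that $0$ is not in the closure of $GT$.

Now suppose that there is no distribution as described. The triples of
marginals of distributions on $\Omega$ form a rational polytope, so a rational
hyperplane separates this polytope from the triple of uniform distributions.
After subtracting means and clearing denominators, we obtain integer-valued
functions $u$, $v$ and $w$ on $L_d$, $L_{d'}$ and $L_{d + d'}$, each with sum
zero, such that
\[
u(\alpha) + v(\beta) + w(\alpha + \beta) > 0
\qquad \text{for all } (\alpha, \beta) \in \Omega.
\]
For $s \in K^\times$, scale the basis vectors $(x^\alpha)^*$, $(x^\beta)^*$ and
$x^\gamma$ by $s^{u(\alpha)}$, $s^{v(\beta)}$ and $s^{w(\gamma)}$. This defines
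a one-parameter subgroup of $G$ that multiplies every term of $T$ by a positive
power of $s$. So $0$ is in the closure of $GT$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
For each prime $p$, apply Proposition~\ref{propn:discrete} with
$d = \fl{a(p - 1)}$ and $d' = \fl{b(p - 1)}$, and put
$(X_p, Y_p) = (\alpha, \beta)/(p - 1)$. If we forget one coordinate, $X_p$ is
uniform on the points of a grid of mesh $1/(p - 1)$ in a polytope. As
$p \to \infty$, these polytopes converge to
$\{ x \in [0, 1]^k : a - 1 \leq \tot{x} \leq a \}$, which has nonempty
interior. Hence $X_p$ converges in distribution to a uniform point of $H(a)$.
The same argument applies to $Y_p$ and $X_p + Y_p$. The pairs $(X_p, Y_p)$ take
values in a fixed compact set, so a subsequence converges in distribution, and
its limit has the required properties.
\end{proof}

\begin{remark}
Kempf's criterion was applied to tensors with large stabilisers by B\"urgisser
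and Ikenmeyer~\cite{BI}. Instability of multiplication tensors, including those
of truncated polynomial rings, plays a part in the cap set
problem~\cite{BCCGNSU}. That problem also led Norin~\cite{Norin} and
Pebody~\cite{Pebody} to construct triples of integer random variables with
prescribed marginals and constant sum, by different methods.
\end{remark}

\section{Gains}
\label{sec:gains}

A list of \demph{weights} is a tuple $\bt = (t_1, \ldots, t_m)$ of positive
reals with sum $1$, where $m \geq 2$. We want to write a random point of a
simplex as a weighted average, using the vertices as much as possible while
spreading the remaining weight evenly.

\begin{definition}
\label{defn:scheme}
A \demph{scheme} for $\bt$ on $\Delta_k$ consists of random points
$X_1, \ldots, X_m$ of $\Delta_k$ and a random nonempty set
$F \sub \{1, \ldots, m\}$ of \demph{free} indices, such that:
\begin{enumerate}
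\item
$Z = \sum_j t_j X_j$ is uniform on $\Delta_k$;

\item
$X_j$ is a vertex whenever $j \notin F$;

\item
\label{part:cost}
there is a constant $c$, the \demph{gain} of the scheme, such that
\[
\E \sum_{j \in F} t_j h(X_j) = (1 - c) \, \E h(Z)
\]
for all bounded Borel functions $h$ on $\Delta_k$.
\end{enumerate}
\end{definition}

For example, taking every $X_j$ to be $Z$ and every index to be free gives a
scheme with gain $0$. On the one-point simplex $\Delta_0$, taking $F = \{1\}$
gives a scheme with gain $1 - t_1$.

The next proof uses the decomposition of a simplex into hypersimplices in the
way proposed in~\cite{HST2}.

\begin{proposition}
\label{propn:equal}
Let $k \geq 0$ and $m \geq 2$. There is a scheme for $(1/m, \ldots, 1/m)$ on
$\Delta_k$ with gain $c_{k,m}$, in which $X_1$ is uniform and the index $1$ is
always free.
\end{proposition}

\begin{proof}
We have just dealt with $k = 0$, so let $k \geq 1$. Take $Z$ uniform on
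$\Delta_k$, and write $mZ = q + u$ with $q = \fl{mZ}$. The integer
$J = m - \tot{q} = \tot{u}$ lies almost surely in $\{1, \ldots, k\}$, and
conditionally on $q$, the vector $u$ is uniform on $H(J)$.

Apply Theorem~\ref{thm:split} repeatedly with $a = 1$, at each step sampling
the two summands from their conditional distribution given their sum. This
gives $u = X_1 + \cdots + X_J$, where each $X_j$ is uniform on $\Delta_k$
conditionally on $q$. Write $q$ as a sum of vertices $X_{J+1} + \cdots + X_m$,
and put $F = \{1, \ldots, J\}$. We obtain a scheme with gain $1 - \E J/m$,
which is $c_{k,m}$ by~\eqref{eq:mean}.
\end{proof}

For two unequal weights, we need a numerical estimate.

\begin{lemma}
\label{lemma:numerical}
Let $k \geq 2$, let $Z$ be uniform on $\Delta_k$, and let $\mu \geq 2$ be real.
Then
\[
\E \tot{\fl{\mu Z}} - \E \tot{\fl{(\mu - 1) Z}} \geq \frac{k + 1}{2^k}.
\]
\end{lemma}

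\begin{proof}
Each coordinate of $Z$ has density $k(1 - x)^{k-1}$ on $[0, 1]$, and is at
least $1/2$ with probability $2^{-k}$. So, writing
\[
\psi(x) = \fl{\mu x} - \fl{(\mu - 1)x} - \mathbf{1}_{[1/2, 1]}(x),
\]
we must show that $\int_0^1 \psi(x) (2 - 2x)^{k-1} \, dx \geq 0$. The
difference of the two integer parts is $0$ or $1$, so $\psi \geq 0$ on
$[0, 1/2)$ and $\psi \leq 0$ on $[1/2, 1]$. Hence
$\psi(x)(2 - 2x)^{k-1} \geq \psi(x)(2 - 2x)$, and it is enough to treat $k = 2$.

In that case, the claim is that $\Phi(\mu) - \Phi(\mu - 1) \geq 1/4$, where
$\Phi(\mu) = \sum_{1 \leq l \leq \mu} (1 - l/\mu)^2$. Let $\theta$ be the
fractional part of $\mu$, and let $B(x) = x(x - \tfrac{1}{2})(x - 1)$. Since
$B(x + 1) - B(x) = 3x^2$, we have $\Phi(\mu) = (B(\mu) - B(\theta))/(3\mu^2)$,
giving
\[
\Phi(\mu) - \Phi(\mu - 1)
=
\frac{1}{3} - \frac{1}{6\mu(\mu - 1)}
+ \frac{B(\theta)}{3} \Bigl( \frac{1}{(\mu - 1)^2} - \frac{1}{\mu^2} \Bigr).
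\]
If $\theta \leq 1/2$ then $B(\theta) \geq 0$, and the right-hand side is at
least $\frac{1}{3} - \frac{1}{12} = \frac{1}{4}$. Otherwise, $\mu \geq 5/2$ and
$B(\theta) \geq -1/8$, and it is at least
$\frac{1}{3} - \frac{2}{45} - \frac{1}{54} > \frac{1}{4}$.
\end{proof}

\begin{proposition}
\label{propn:unequal}
Let $k \geq 0$ and $0 < t \leq 1/2$. There is a scheme for $(t, 1 - t)$ on
$\Delta_k$ with gain at least $t(k + 1)/2^k$.
\end{proposition}

\begin{proof}
For $k = 0$, there is a scheme with gain $1 - t \geq t$.

For $k = 1$, identify $\Delta_1$ with $[0, 1]$. Choose the index $1$ with
probability $t$ and the index $2$ with probability $1 - t$. Make the chosen
index the only free one, let its point be uniform, and let the other point be
$0$ or $1$ with equal probability. The four cases contribute density $1/2$ to
$Z$ on the intervals $[0, t]$, $[1 - t, 1]$, $[0, 1 - t]$ and $[t, 1]$, so $Z$
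is uniform. The gain is $1 - t^2 - (1 - t)^2 = 2t(1 - t) \geq t$.

Now let $k \geq 2$ and put $\mu = 1/t$. Write $V(a)$ for the volume of $H(a)$,
taken to be $0$ when $a \notin (0, k + 1)$. For integers $s$, write $N(s)$ for
the number of $q \in \N^{k+1}$ with $\tot{q} = s$; this is $\binom{s + k}{k}$
for $s \geq 0$ and $0$ otherwise. The sequence $N$ is log-concave, and so is
the function $V$, by the Brunn--Minkowski inequality.

For $\nu > 0$, the decomposition into integer and fractional parts shows that a
uniform point of $\nu \Delta_k$ can be generated as follows. Choose an integer
$S_\nu$, taking the value $s$ with probability proportional to
$N(s) V(\nu - s)$. Given that $S_\nu = s$, choose $q \in \N^{k+1}$ uniformly
subject to $\tot{q} = s$, independently choose $u$ uniformly in $H(\nu - s)$,
and return $q + u$.

For $s < s'$, log-concavity gives
\begin{align*}
V(\mu - s') \, V(\mu - 1 - s) &\geq V(\mu - s) \, V(\mu - 1 - s'), \\
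N(s' - 1) \, N(s) &\geq N(s - 1) \, N(s').
\end{align*}
These inequalities say that $S_{\mu - 1}$, $S_\mu$ and $S_{\mu - 1} + 1$ are
increasing in the likelihood ratio order, and therefore in the usual stochastic
order. So if we realise $S_{\mu - 1}$ and $S_\mu$ by applying their quantile
functions to the same uniform variable, then almost surely
$S_\mu - S_{\mu - 1} \in \{0, 1\}$. Write $s = S_{\mu - 1}$, and choose
$q \in \N^{k+1}$ uniformly subject to $\tot{q} = s$. There are two cases.

If $S_\mu = s$, then both $V(\mu - 1 - s)$ and $V(\mu - s)$ are positive. Using
Theorem~\ref{thm:split}, choose a pair $(X_1, u)$, independently of $q$, such
that $X_1$, $u$ and $X_1 + u$ are uniform on $\Delta_k$, $H(\mu - 1 - s)$ and
$H(\mu - s)$. Put $F = \{1, 2\}$.

If $S_\mu = s + 1$, let $X_1$ be $e_i$ with probability
$(q_i + 1)/(s + k + 1)$. Then $q + X_1$ is uniform among the vectors in
$\N^{k+1}$ with sum $s + 1$. (This is a step of P\'olya's urn; it is applied to
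Minkowski sums in~\cite{FLZ}.) Independently choose $u$ uniformly in
$H(\mu - 1 - s)$, and put $F = \{2\}$.

In both cases, define $X_2 = (q + u)/(\mu - 1)$. By the description above,
$q + u$ is uniform on $(\mu - 1)\Delta_k$ and $X_1 + q + u$ is uniform on
$\mu\Delta_k$. That is, $X_2$ and $tX_1 + (1 - t)X_2$ are both uniform on
$\Delta_k$. We therefore have a scheme whose gain is $t$ times the probability
of the second case. That probability is $\E S_\mu - \E S_{\mu - 1}$, and
Lemma~\ref{lemma:numerical} completes the proof.
\end{proof}

\section{Sup-convolution}
\label{sec:supconv}

Let $C \sub \R^k$ be a compact convex set with nonempty interior, where
$k \geq 1$. For bounded functions $f_1, \ldots, f_m \colon C \to \R$, put
\[
(f_1 * \cdots * f_m)(z)
=
\sup \Bigl\{ \frac{1}{m} \sum_j f_j(x_j) :
x_j \in C, \ \frac{1}{m} \sum_j x_j = z \Bigr\}.
\]
If the $f_j$ are Borel then this function is Lebesgue measurable, its strict
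superlevel sets being analytic.

\begin{theorem}
\label{thm:supconv}
Let $f, g \colon C \to \R$ be bounded Borel functions, and let $m \geq 2$. Then
\begin{align*}
\int_C (f^{*m} - f)
&\geq c_{k,m} \int_C (\hat{f} - f), \\
\int_C \Bigl( f * g - \frac{f + g}{2} \Bigr)
&\geq \frac{k + 1}{2^{k+1}} \int_C (\hat{f} - f).
\end{align*}
\end{theorem}

Both constants are best possible, by
Example~\ref{egs:sharp}(\ref{eg:function}), taking $g = 0$ for the second.

\begin{proof}
Denote the two integrands on the left by $D$ and $D'$. Both are nonnegative.

Let $\sigma \sub C$ be a $k$-dimensional simplex, and let $\ell$ be the affine
function agreeing with $f$ at its vertices. Transport the scheme of
Proposition~\ref{propn:equal} to $\sigma$. Since $\ell$ is affine and
$f - \ell$ vanishes at the vertices,
\[
\E (f^{*m} - \ell)(Z)
\geq
\E \sum_{j \in F} \frac{1}{m} (f - \ell)(X_j)
=
(1 - c_{k,m}) \, \E (f - \ell)(Z).
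\]
Rearranging,
\begin{equation}
\label{eq:local}
\int_\sigma D \geq c_{k,m} \int_\sigma (\ell - f).
\end{equation}
When $m = 2$, we have
\[
(f * g)(Z) \geq \tfrac{1}{2}\bigl(f(X_1) + f(X_2)\bigr)
+ \tfrac{1}{2}(g - f)(X_1),
\]
and $X_1$ has the same distribution as $Z$. So the same calculation
gives~\eqref{eq:local} with $D'$ in place of $D$. The rest of the argument
applies equally to $D$ and $D'$.

Let $S \sub C$ be a finite set that affinely spans $\R^k$, and let $\phi_S$ be
the least concave function on $\conv(S)$ that is at least $f$ on $S$. Then
$\conv(S)$ is tiled by polytopes on which $\phi_S$ is affine, with vertices in
$X = \{ x \in S : \phi_S(x) = f(x) \}$. Tile each of them by $X$-empty
simplices (Lemma~\ref{lemma:tiling}). On each simplex, $\ell = \phi_S$.
Summing~\eqref{eq:local} and using $D \geq 0$ gives
\begin{equation}
\label{eq:finite}
\int_C D \geq c_{k,m} \int_{\conv(S)} (\phi_S - f).
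\end{equation}

Finally, choose such sets $S_1 \sub S_2 \sub \cdots$ so that the points
$(x, f(x))$ with $x \in \bigcup_i S_i$ are dense in the graph of $f$. The sets
$\conv(S_i)$ cover the interior of $C$, and there the functions $\phi_{S_i}$
increase to a concave, hence continuous, function $\phi \leq \hat{f}$. Let
$z = \sum \lambda_j x_j$ be an expression of an interior point as a convex
combination of points of $C$. Approximating each $(x_j, f(x_j))$ by points of
our dense set and using continuity at $z$, we find that
$\phi(z) \geq \sum \lambda_j f(x_j)$. So $\phi = \hat{f}$ on the interior of
$C$. The result follows from~\eqref{eq:finite} by bounded convergence.
\end{proof}

\section{Sets that almost fill a simplex}
\label{sec:simplex}

Fix $n \geq 2$ and weights $\bt = (t_1, \ldots, t_m)$, and write
$t_* = \min_j t_j$. For a compact set $A \sub \R^n$, put
\[
A_\bt = t_1 A + \cdots + t_m A,
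\]
so that $A \sub A_\bt \sub \conv(A)$. We will show that when $A$ almost fills
an $n$-simplex, the volume missing from $A_\bt$ is governed by schemes on the
\emph{proper} faces. This is why the constant for sets in $\R^n$ is the
constant for functions on $\R^{n-1}$.

Three lemmas are needed. The first says that nothing is missing from $A_\bt$
away from the boundary.

\begin{lemma}
\label{lemma:interior}
Let $A \sub P \sub \R^n$ be compact, and let $B \sub P$ be a ball with centre
$z$. If $2|P \setminus A| < t_*^n |B|$ then $z \in A_\bt$.
\end{lemma}

\begin{proof}
The set of $w \in B - z$ such that $z + (1 - t_1)w \notin A$ has volume at most
$t_*^{-n} |P \setminus A|$, and the same holds for $z - t_1 w$. So for some
$w$, both points are in $A$. Their average with weights $t_1$ and
$t_2 + \cdots + t_m$ is $z$.
\end{proof}

The second controls the directions transverse to a face. For $d \geq 1$ and
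$L > 0$, write $O_L = \{ w \in [0, \infty)^d : \tot{w} \leq L \}$. We argue one
ray at a time, as in the complemented Brunn--Minkowski inequalities of Milman
and Rotem~\cite{MR}.

\begin{lemma}
\label{lemma:orthant}
Let $F \sub \{1, \ldots, m\}$ be nonempty, and for $j \in F$, let $W_j$ be a
compact subset of $O_L$, possibly empty. Then
\[
\Bigl| O_{t_* L} \setminus \sum_{j \in F} t_j W_j \Bigr|
\leq
\sum_{j \in F} t_j \, |O_L \setminus W_j|.
\]
\end{lemma}

\begin{proof}
First let $W_j \sub [0, L]$ be compact, and write $W = \sum_{j \in F} t_j W_j$
and $T = \sum_{j \in F} t_j$. For $0 \leq r \leq L$, put
$g_j(r) = |[r, L] \setminus W_j|$. We claim that whenever
$0 \leq Tr \leq t_* L$,
\begin{equation}
\label{eq:tail}
\bigl| [Tr, t_* L] \setminus W \bigr| \leq \sum_{j \in F} t_j g_j(r).
\end{equation}
If some $W_j$ misses $[r, L]$ then $t_j g_j(r) = t_j(L - r) \geq t_* L - Tr$,
and there is nothing to prove. Otherwise, each $W_j \cap [r, L]$ has a least
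element $a_j \leq r + g_j(r)$. Fix $i \in F$. The subset
$t_i W_i + \sum_{j \neq i} t_j a_j$ of $W$ covers the interval
$t_i [r, L] + \sum_{j \neq i} t_j a_j$, apart from a set of length
$t_i g_i(r)$. This interval begins no later than
$Tr + \sum_{j \neq i} t_j g_j(r)$ and ends no earlier than $t_* L$, proving the
claim.

It follows that
\begin{equation}
\label{eq:ray}
\int_{[0, t_* L] \setminus W} s^{d-1} \, ds
\leq
T^{d-1} \sum_{j \in F} t_j \int_{[0, L] \setminus W_j} s^{d-1} \, ds.
\end{equation}
Indeed, for $d = 1$ this is~\eqref{eq:tail} with $r = 0$, and for $d \geq 2$ it
is obtained by integrating~\eqref{eq:tail} against
$(d - 1) T^{d-1} r^{d-2} \, dr$.

Now take $W_j \sub O_L$, and parametrise each ray from the origin by
$s = \tot{w}$. The intersection of a ray with $\sum t_j W_j$ contains the
weighted sum of its intersections with the $W_j$. Apply~\eqref{eq:ray} to
these, note that $T \leq 1$, and integrate over the rays.
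\end{proof}

The third lemma moves the free points of a scheme away from the boundary. Write
$\Delta_k^\lambda$ for the set of points of $\Delta_k$ whose coordinates are
all at least $\lambda$.

\begin{lemma}
\label{lemma:patch}
Suppose that there is a scheme for $\bt$ on $\Delta_k$ with gain at least $c$,
and let $\lambda, \eps \in (0, 1)$. Then for all sufficiently small $\rho > 0$,
there exist $X_1, \ldots, X_m$ and $F$ satisfying conditions~(i) and~(ii) of
Definition~\ref{defn:scheme}, such that $X_j \in \Delta_k^\rho$ whenever
$j \in F$ and $Z \in \Delta_k^\lambda$, and such that
\[
\E \Bigl[ \mathbf{1}_{Z \in \Delta_k^\lambda} \sum_{j \in F} t_j h(X_j) \Bigr]
\leq
(1 - c + \eps) \, \E h(Z)
\]
for all bounded Borel functions $h \geq 0$ on $\Delta_k$.
\end{lemma}

\begin{proof}
This is trivial for $k = 0$, so let $k \geq 1$ and $\rho \leq \lambda/2$. Start
with the given scheme, and let $E$ be the event that $Z \in \Delta_k^\lambda$
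but some free point lies outside $\Delta_k^\rho$. By
Definition~\ref{defn:scheme}(\ref{part:cost}) applied to the indicator function
of $\Delta_k \setminus \Delta_k^\rho$, the probability of $E$ tends to $0$ with
$\rho$.

Let $W$ be independent of the scheme and uniform on the set of vectors in
$[-\lambda/2, \lambda/2]^{k+1}$ whose coordinates sum to $0$. On the event $E$,
make all indices free, replace $X_1$ by $Z + (1 - t_1)W$, and replace every
other $X_j$ by $Z - t_1 W$. This does not change $Z$, and the new points lie in
$\Delta_k^\rho$. Conditionally on the original scheme, each new point has
density at most $M$ with respect to the uniform distribution, where $M$ depends
only on $k$, $\lambda$ and $t_*$. So $E$ contributes at most
$M \Pr(E) \, \E h(Z)$ to the expectation, while its complement contributes at
most $(1 - c) \, \E h(Z)$. For small $\rho$, we have $M \Pr(E) \leq \eps$.
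\end{proof}

\begin{proposition}
\label{propn:simplex}
Suppose that for each $k \in \{0, \ldots, n - 1\}$, there is a scheme for $\bt$
on $\Delta_k$ with gain at least $c$. For all $\eps \in (0, 1)$, there exists
$\eta > 0$ with the following property. If $\sigma$ is an $n$-simplex and
$A \sub \sigma$ is a compact set containing its vertices, with
$|\sigma \setminus A| \leq \eta |\sigma|$, then
\[
|\sigma \setminus A_\bt| \leq (1 - c + 2\eps) \, |\sigma \setminus A|.
\]
\end{proposition}

\begin{proof}
By affine invariance, we may take $\sigma = \Delta_n$. Write
$G = \Delta_n \setminus A$ and $G' = \Delta_n \setminus A_\bt$, so that
$G' \sub G$.

We first choose a scale that separates the faces. Put $\lambda_1 = 1/(n + 2)$.
Given $\lambda_s$, choose $\rho_s \leq \lambda_s/2$ small enough for
Lemma~\ref{lemma:patch} to apply with $\lambda = \lambda_s$ for all
$k \leq n - 1$, and put
\[
L_s = \rho_s/3,
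\qquad
\lambda_{s+1} = t_* L_s/n.
\]
Fix an integer $N \geq (n + 1)/\eps$. None of these numbers depends on $A$. By
Lemma~\ref{lemma:interior}, we can choose $\eta$ so that
$|G| \leq \eta|\Delta_n|$ implies $\Delta_n^{\lambda_N} \sub A_\bt$.

The intervals $(\lambda_{s+1}, \lambda_s]$ are disjoint, and each point has
$n + 1$ coordinates. So for some $s \leq N$, the points of $G$ with a
coordinate in $(\lambda_{s+1}, \lambda_s]$ form a set of volume at most
$\eps|G|$. Fix this $s$, and write $\lambda$, $\rho$ and $L$ for $\lambda_s$,
$\rho_s$ and $L_s$. Every other point of $G'$ belongs to one of the sets
\[
T_I = \{ z \in \Delta_n :
z_i > \lambda \text{ for } i \in I, \
z_i \leq \lambda_{s+1} \text{ for } i \notin I \},
\]
where $I \sub \{0, \ldots, n\}$. Here $I$ is nonempty because
$\lambda < 1/(n + 1)$, and $I$ is a proper subset by the choice of $\eta$.

Fix a nonempty proper subset $I$, with $k + 1$ elements, and put $d = n - k$.
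Identify $\Delta_k$ with the face spanned by the $e_i$ with $i \in I$. For
$w \in \R^d$, let $\iota(w) \in \R^{n+1}$ have coordinates $w$ outside $I$, and
all coordinates in $I$ equal to $-(\sum_j w_j)/(k + 1)$. Then
\[
\aff(\Delta_k) \times \R^d \to \aff(\Delta_n),
\qquad
(x, w) \mapsto x + \iota(w)
\]
is an affine bijection. Since $n\lambda_{s+1} = t_* L$, we have
$T_I \sub \Delta_k^\lambda + \iota(O_{t_* L})$. Put
\[
U_I = \Delta_k^\rho + \iota(O_L).
\]
At a point of $U_I$, the coordinates in $I$ are at least $\rho - L = 2L$, and
the others lie in $[0, L]$. Hence the sets $U_I$ are contained in $\Delta_n$,
and they are disjoint as $I$ varies.

For $x \in \Delta_k^\rho$ and $z \in \Delta_k^\lambda$, define
\begin{align*}
h(x) &= \bigl| \{ w \in O_L : x + \iota(w) \notin A \} \bigr|, \\
h'(z) &= \bigl| \{ w \in O_{t_* L} : z + \iota(w) \notin A_\bt \} \bigr|,
\end{align*}
and extend $h$ and $h'$ by zero to Borel functions on $\Delta_k$. Take $X_j$,
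$F$ and $Z$ as in Lemma~\ref{lemma:patch}. Suppose that
$Z \in \Delta_k^\lambda$, and for $j \in F$, put
$W_j = \{ w \in O_L : X_j + \iota(w) \in A \}$. For $j \notin F$, the point
$X_j$ is a vertex and so lies in $A$. Therefore
\[
Z + \iota \Bigl( \sum_{j \in F} t_j W_j \Bigr) \sub A_\bt,
\]
and Lemma~\ref{lemma:orthant} gives $h'(Z) \leq \sum_{j \in F} t_j h(X_j)$.
Taking expectations, $\E h'(Z) \leq (1 - c + \eps) \, \E h(Z)$. By Fubini's
theorem, it follows that
\[
|G' \cap T_I| \leq (1 - c + \eps) \, |G \cap U_I|.
\]
Sum over $I$, and add the volume of at most $\eps|G|$ that was set aside.
\end{proof}

\section{The main theorem}
\label{sec:main}

It remains to pass from a simplex to an arbitrary convex hull. Although $A$
almost fills its hull, it need not almost fill each simplex of a tiling. This
does no harm if the simplices are cones from a central point.

\begin{proposition}
\label{propn:hull}
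Let $n \geq 2$, and suppose that for each $k \in \{0, \ldots, n - 1\}$, there
is a scheme for $\bt$ on $\Delta_k$ with gain at least $c$. For all
$\eps \in (0, 1)$, there exists $\eta' > 0$ such that every compact
$A \sub \R^n$ with $|\conv(A) \setminus A| < \eta' |\conv(A)|$ satisfies
\[
|A_\bt \setminus A| \geq (c - 2\eps) \, |\conv(A) \setminus A|.
\]
\end{proposition}

\begin{proof}
Take $\eta < 1$ as in Proposition~\ref{propn:simplex}, and put
$\theta = \eps\eta/n$. Write $P = \conv(A)$. By John's ellipsoid theorem, we
may assume that $B \sub P \sub nB$, where $B$ is the unit ball. Then
$|P \setminus A| < \eta' n^n |B|$, so if $\eta'$ is small, $A$ contains a point
$o$ of $\frac{1}{2}B$. Every point of $\theta o + (1 - \theta)P$ is the centre
of a ball of radius $\theta/2$ in $P$. Hence by Lemma~\ref{lemma:interior},
\begin{equation}
\label{eq:inner}
\theta o + (1 - \theta)P \sub A_\bt,
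\end{equation}
provided that $\eta'$ is small enough in terms of $n$, $t_*$ and $\theta$.

Let $X \sub A$ be a finite set with $o$ in the interior of $\conv(X)$. Tile
each facet of $\conv(X)$ by $X$-empty simplices (Lemma~\ref{lemma:tiling}). The
cones on these from $o$ tile $\conv(X)$, and their vertices are in $A$. We
claim that each cone $\sigma$ satisfies
\begin{equation}
\label{eq:cone}
|\sigma \setminus A_\bt| \leq (1 - c + 2\eps) \, |\sigma \setminus A|.
\end{equation}
If $|\sigma \setminus A| \leq \eta|\sigma|$, this follows from
Proposition~\ref{propn:simplex} applied to $A \cap \sigma$. If not,
then~\eqref{eq:inner} gives
\[
|\sigma \setminus A_\bt|
\leq \bigl( 1 - (1 - \theta)^n \bigr) |\sigma|
\leq \eps\eta|\sigma|
\leq \eps \, |\sigma \setminus A|,
\]
which is enough because $c \leq 1$.

Sum~\eqref{eq:cone} over the cones, and let $X$ increase through a countable
dense subset of $A$. We obtain
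$|P \setminus A_\bt| \leq (1 - c + 2\eps) |P \setminus A|$. Since
$A \sub A_\bt \sub P$, this is the desired inequality.
\end{proof}

To put the smallness hypothesis in its usual form, we use the following
consequence of the main theorem of~\cite{HST1}. The size of their constant
plays no part.

\begin{theorem}[van Hintum, Spink and Tiba]
\label{thm:qual}
Let $n \geq 2$, $t \in (0, 1)$ and $\eta' > 0$. There exists $\delta > 0$ such
that every compact $A \sub \R^n$ of positive volume with
$|tA + (1 - t)A| \leq (1 + \delta)|A|$ satisfies
$|\conv(A) \setminus A| < \eta'|A|$.
\end{theorem}

\begin{theorem}
\label{thm:main}
Let $n \geq 2$, $m \geq 2$, $0 < t \leq 1/2$ and $\eps > 0$. There exists
$\delta > 0$ such that for all compact sets $A \sub \R^n$ of positive volume:
\begin{enumerate}
\item
\label{part:main-t}
if $|tA + (1 - t)A| \leq (1 + \delta)|A|$, then
\[
|\conv(A) \setminus A|
\leq
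\Bigl( \frac{2^{n-1}}{n} + \eps \Bigr) \frac{1}{t} \,
\bigl| (tA + (1 - t)A) \setminus A \bigr|;
\]

\item
\label{part:main-m}
if the $m$-fold average $A(m) = (A + \cdots + A)/m$ satisfies
$|A(m)| \leq (1 + \delta)|A|$, then
\[
|\conv(A) \setminus A|
\leq
\Bigl( \frac{1}{c_{n-1,m}} + \eps \Bigr) \, |A(m) \setminus A|.
\]
\end{enumerate}
The constant $2^{n-1}/n$ is the least for which~(\ref{part:main-t}) holds for
all $t$, and for each $m$, the constant $1/c_{n-1,m}$ is the least for
which~(\ref{part:main-m}) holds.
\end{theorem}

\begin{proof}
Let $\bt$ be $(t, 1 - t)$ or $(1/m, \ldots, 1/m)$. Since $A_\bt$ contains
$t_1 A + (1 - t_1)A$, Theorem~\ref{thm:qual} shows that $A$ satisfies the
hypothesis of Proposition~\ref{propn:hull} once $\delta$ is small enough.

For~(\ref{part:main-t}), the sequence $(k + 1)/2^k$ is nonincreasing, so
Proposition~\ref{propn:unequal} provides schemes with gain at least
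$tn/2^{n-1}$ for all $k \leq n - 1$. For~(\ref{part:main-m}),
Proposition~\ref{propn:equal} and Lemma~\ref{lemma:monotone} provide schemes
with gain at least $c_{n-1,m}$. Both inequalities now follow from
Proposition~\ref{propn:hull}, applied with a sufficiently small value of its
parameter $\eps$.

Example~\ref{egs:sharp}(\ref{eg:set}) shows that the constant
in~(\ref{part:main-m}) cannot be lowered. Taking $m = 2$ and $t = 1/2$, it
shows the same for~(\ref{part:main-t}).
\end{proof}

\begin{remarks}
\begin{enumerate}
\item
The smallness hypothesis cannot be removed, as the union of a ball and a
distant point shows. Nor can $\eps$ be taken to be $0$. Let $A \sub \R^2$ be
the union of the point $(\frac{1}{2}, s)$ and the triangle with vertices
$(0, 0)$, $(1, 0)$ and $(\frac{1}{2}, -1)$, where $0 < s < 1$. Then
$|\conv(A) \setminus A| = s/2$ and $|A(2) \setminus A| = s/4 - s^2/8$, so the
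ratio is strictly greater than $2$.

\item
Compactness is only a convenience. Let $A$ be a measurable set of finite
positive volume, and measure its averages by inner measure. Choose compact
subsets $A_1 \sub A_2 \sub \cdots$ of $A$ whose union is dense and of full
measure in $A$. Applying Theorem~\ref{thm:main} to these and passing to the
limit gives the same inequalities for $A$, with $\delta/2$ in place of
$\delta$.

\item
Two finer questions are not settled here. For a fixed $t < 1/2$, we do not
claim that the constant in Theorem~\ref{thm:main}(\ref{part:main-t}) is the
best one. And the averages in~\cite{HST2} are realised by volume-preserving
maps, whereas Theorem~\ref{thm:split} produces only a joint distribution. That
is all the inequalities require, but we do not know an explicit construction
that works in every dimension.
\end{enumerate}
\end{remarks}

\end{document}
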